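\documentclass[10pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{(\Alph{assumption})}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\en}{\mathfrak e}
\newcommand{\fj}{\mathfrak j}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
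\newcommand{\bL}{\mathbf L}
\newcommand{\wh}{\widehat}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title[Luttinger liquid universality]{Luttinger Liquid Universality for One-Dimensional Quantum Gases: The Case of Convex Repulsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that one-dimensional Bose and spinless Fermi gases with a convex, strongly repulsive pair
potential are Luttinger liquids at every density and every coupling strength. At fixed particle number,
the whole excitation spectrum on the scale of the inverse volume converges to the one predicted by
Haldane, with the predicted momenta and multiplicities. The sound velocity is determined by the
compressibility, and the density fluctuations are Gaussian. The result covers the dipolar and the
van der Waals gas and uses neither integrability nor a small parameter. We view the ground state as the
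equilibrium of a generalized Dyson Brownian motion and adapt the localization by maximum principle
from the proof of cusp universality~\cite{CEKS}. An identity for the square of the linearized generator
takes the place of an explicit formula for the drift.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study $N$ identical quantum particles on a circle of length $L$ that repel each other through a fixed
pair potential, in the limit $N,L\to\infty$ at positive density. Haldane's \emph{Luttinger liquid
conjecture}~\cite{H1,H2} states that the low energy behaviour of such a gas is universal. All excitations of
energy $O(1/L)$ should consist of non-interacting phonons and a quantized current. The potential should
enter only through the sound velocity, and this velocity should be given by the second derivative of the
ground state energy in the density.

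Rigorous results on the conjecture are mainly of two kinds. The first kind concerns solvable systems, such
as the Luttinger model~\cite{ML}, the Calogero--Sutherland gas~\cite{Sut}, and models accessible by the
Bethe ansatz. We refer to~\cite{Koz} for the XXZ chain, to~\cite{DKLM} for the related six-vertex model and
to~\cite{Ris} for a recent review of the Lieb--Liniger gas. The second kind uses the constructive
renormalization group, which gives anomalous exponents and Haldane's relations for non-solvable models
at small coupling~\cite{BGPS,BM,BFM}. To our knowledge the conjecture has remained open for gases that are
neither solvable nor weakly coupled. A standard example is the dipolar gas, with potential
$\lambda|x|^{-3}$, for which there is numerical evidence~\cite{AABL,CODC}.

In this paper we prove the spectral form of the conjecture, at fixed particle number, for convex potentials
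that diverge like a power larger than two at the origin and decay like a power larger than one at infinity.
The density and the strength of the potential are arbitrary.

Our starting point comes from random matrix theory. Let $\psi$ be the ground state. After conjugation by
$\psi$ the Hamiltonian generates the diffusion with drift $\nabla\log\psi$, which we call the \emph{ground
state flow}. For the inverse square potential this is the circular Dyson Brownian motion (DBM). In their
proof of cusp universality, Cipolloni, Erd\H os, Kr\"uger and Schr\"oder~\cite{CEKS}, building
on~\cite{EY,BEYY,LY}, differentiate a family of DBMs driven by the same noise. The derivative solves a heat
equation on the particle labels. Its maximum principle and its finite speed of propagation allow them to
localize the dynamics, and to obtain rigidity from the flow itself for a process to which no local law applies.
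We use this mechanism for the ground state flow, whose linearization is again a heat equation when the
potential is convex. Three difficulties arise that are absent for DBM.

The first is that the drift is unknown. The rates of the heat equation are no longer $(x_i-x_j)^{-2}$, and
we have no pointwise lower bound on them. The Sobolev and Nash inequalities of~\cite{CEKS} are therefore
unavailable. We show instead that the \emph{square} of the linearized generator is a sum of three
non-negative operators, one of which is the Hessian of the potential. This gives optimal rigidity. The
identity is a third order relative of Bochner's formula; such iterated gradients were studied in~\cite{Led}.

The second is that there is no reference ensemble to couple to, and the sound velocity is not explicit. We
have to show that on low energy states the stress may be replaced by a multiple of the density. This is a
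homogenization problem. Here we follow the philosophy of Helffer and Sj\"ostrand~\cite{HS} and of Naddaf
and Spencer~\cite{NS}, see also~\cite{GOS}. For uniformly convex lattice gradient fields, Armstrong and
Wu~\cite{AW} proved that the surface tension is $C^2$ and that its Hessian is the homogenized matrix.
Spohn~\cite{Spo} argued on physical grounds that the world lines of a one-dimensional quantum gas should be
treated as such a surface. Those theorems do not apply to a gas: time is continuous, the range is infinite, and
the second derivative of the potential is neither bounded nor bounded away from zero. The maximum principle
is what makes our corrector bounded and local.

The third is that constructing the phonons, which goes back to Feynman's trial states~\cite{Fey}, does not
exclude other low lying states. We exclude them by showing that the gradient of the lowest such state would
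produce a still lower one.

\bigskip
\noindent\textbf{Notations and conventions.}
The mean spacing $\ell=L/N$ always lies in a fixed compact subinterval of $(0,\infty)$, and $N$ is large. We
write $f\lesssim g$ if $f\le Cg$ with $C$ depending only on the potential and on this interval, and $f\sim g$
if $f\lesssim g\lesssim f$. Further dependencies are shown by subscripts. Inner products are antilinear in the
first argument, while $v\cdot v'=\sum_jv_jv_j'$ is bilinear. Vectors in $\mathbb C^N$ are extended
$N$-periodically. Wave numbers $k,q$ belong to $(2\pi/N)\Z\cap(-\pi,\pi]$.

\section{Main results}

We make the following assumptions on the pair potential $w\in C^\infty(0,\infty)$.

\begin{assumption}[Convexity]\label{A}
We have $w''(x)>0$ for all $x>0$.
\end{assumption}

\begin{assumption}[Strong repulsion]\label{B}
There are $\alpha>2$ and $c,C_n>0$ such that $w''(x)\ge cx^{-\alpha-2}$ and
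$|w^{(n)}(x)|\le C_nx^{-\alpha-n}$ for $0<x\le1$ and $n\ge0$.
\end{assumption}

\begin{assumption}[Summable tail]\label{C}
There is $\sigma>1$ such that $|w^{(n)}(x)|\le C_nx^{-\sigma-n}$ for $x\ge1$ and $n\ge0$.
\end{assumption}

It follows that $w>0$ and $w'<0$, and we may assume $\sigma\le\alpha$. The assumptions hold for
$w(x)=\lambda x^{-\alpha}$ with any $\lambda>0$ and $\alpha>2$.

Given $N$ distinct points of $\R/L\Z$, we list their lifts to $\R$ in increasing order as $(x_j)_{j\in\Z}$, so
that $x_{j+N}=x_j+L$. The Hamiltonian is
\begin{equation}\label{ham}
\mathbf H=-\frac12\sum_{j=1}^N\partial_j^2+W,\qquad W=\sum_{j=1}^N\sum_{r\ge1}w(x_{j+r}-x_j).
\end{equation}
It acts on symmetric (bosonic) or antisymmetric (fermionic) functions on $(\R/L\Z)^N$, and is defined as the
Friedrichs extension from smooth functions supported away from collisions. It commutes with the total
momentum $-\ii\sum_j\partial_j$. We write $E_N=N\en_N(\ell)$ for the bosonic ground state energy.

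\begin{theorem}\label{thm:spec}
Let $w$ satisfy Assumptions~\ref{A}--\ref{C}.
\begin{enumerate}
\item[(i)] The limit $\en=\lim_N\en_N$ exists, belongs to $C^2(0,\infty)$ and satisfies $\en''>0$.
\item[(ii)] Let $N/L\to\rho\in(0,\infty)$ and define
\begin{equation}\label{vel}
v_J=\pi\rho,\qquad v_N=\frac1\pi\frac{\mathrm d^2}{\mathrm d\rho^2}\big[\rho\,\en(1/\rho)\big],
\qquad v_s=\sqrt{v_Jv_N}.
\end{equation}
For $J\in\Z$ and a finitely supported sequence $\mathbf n=(n_m)_{m\in\Z\setminus\{0\}}$ of non-negative
integers let
\[
\mathcal E(J,\mathbf n)=\frac\pi2v_JJ^2+2\pi v_s\sum_m|m|n_m .
\]
Fix $\Lambda>0$ that is not a value of $\mathcal E$. For large $N$, the spectral subspace of $\mathbf H$ below
$E_N+\Lambda/L$ has an orthonormal basis of joint eigenvectors of energy and momentum indexed by the pairs
$(J,\mathbf n)$ with $\mathcal E(J,\mathbf n)<\Lambda$, where $J$ is even for bosons and $J\equiv N-1\pmod 2$
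for fermions. Their energies and momenta are
\begin{equation}\label{haldane}
E_N+\frac{\mathcal E(J,\mathbf n)+o(1)}{L}\qquad\text{and}\qquad
\frac{\pi JN}{L}+\frac{2\pi}{L}\sum_mmn_m .
\end{equation}
\end{enumerate}
\end{theorem}

The fluctuations in the ground state are governed by the \emph{Luttinger parameter} $K=\sqrt{v_J/v_N}$.

\begin{theorem}\label{thm:fluct}
Under the same assumptions, let $N/L\to\rho$ and sample the particles from a ground state of $\mathbf H$ with
definite momentum.
\begin{enumerate}
\item[(i)] The density modes $\sum_{j=1}^Ne^{2\pi\ii mx_j/L}$, $m=1,2,\dots$, converge in finite dimensional
distributions, together with their second moments, to $\sqrt{Km}\,Z_m$. Here the $Z_m$ are independent
standard complex Gaussians.
\item[(ii)] Let $j\to\infty$ with $j\le N/2$. The distance from a uniformly chosen particle to its $j$-th right
neighbour is asymptotically normal, with variance $(1+o(1))K(\pi\rho)^{-2}\log j$.
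\end{enumerate}
\end{theorem}

\begin{remark}
(i) The limits in Theorem~\ref{thm:fluct} are those of a log-gas with $\beta=2/K$, compare~\cite{BMP}. The proof
also gives the joint law at different imaginary times, see~\eqref{OU}.

(ii) Luttinger liquid theory makes further predictions that we do not prove. These are the $1/L$ corrections to
$E_N$ and to the energy of adding particles, and the power laws of pointwise correlation functions. Potentials that
are bounded or only mildly singular at the origin are not covered.
\end{remark}

\section{Ground state flow}\label{sec:flow}

In this section we introduce the flow, state two propositions about it and deduce the main theorems from them.

Let $\Omega=\{x\in\R^N:x_1<\dots<x_N<x_1+L\}$ and let $g_j=x_{j+1}-x_j$ be the gaps. The quotient $\Sigma$ of
$\Omega$ by simultaneous translations is an open simplex. We regard functions on $\Sigma$ as translation invariant
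functions on $\Omega$. Let $H=-\frac12\Delta+W$ on $L^2(\Sigma)$, with Dirichlet boundary conditions. Let $\psi>0$
be its normalized ground state, whose energy is $E_N$. We write $\E$, $\ip{\cdot,\cdot}$ and $\|\cdot\|$ for the
expectation, inner product and $L^2$ norm of $\mu=\psi^2\dd x$. For vector fields we set
$\ip{v,v'}=\sum_{j=1}^N\ip{v_j,v_j'}$. The label shift $\tau$, defined by $\tau g_j=g_{j+1}$, preserves $\mu$.

The ground state flow and its non-negative generator are
\begin{equation}\label{flow}
\mathrm dX_t=b(X_t)\dd t+\mathrm dB_t,\qquad b=\nabla\log\psi,\qquad
\cL=\psi^{-1}(H-E_N)\psi=-\tfrac12\Delta-b\cdot\nabla .
\end{equation}
Here $B$ is a standard Brownian motion in $\R^N$. The operator $\cL$ has discrete spectrum, commutes with $\tau$,
and satisfies $\ip{f,\cL f}=\frac12\|\nabla f\|^2$. On vector fields it acts componentwise. Set
\[
M=-\nabla^2\log\psi,\qquad \cA=\cL+M,\qquad \cS=\bigcap_{n\ge1}\operatorname{Dom}(\cL^n),\qquad
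\|f\|_{-1}=\|\cL^{-1/2}(f-\E f)\| .
\]
A smooth function on $\Sigma$ is \emph{tempered} if it and each of its derivatives is bounded by a constant times a
power of $1/\min_jg_j$. The following facts for fixed $N$ are proved in Appendix~\ref{app:reg}.

\begin{lemma}\label{lem:reg}
\begin{enumerate}
\item[(i)] The functions $W$ and $b_j$ are tempered. The space $\cS$ is invariant under differentiation and under
multiplication by tempered functions, and integration by parts on $\cS$ produces no boundary terms. Moreover
$\|Mv\|\lesssim_N\|\cL v\|+\|v\|$ for $v\in\cS^N$.
\item[(ii)] We have $(Mv)_i=\sum_{j\ne i}c_{ij}(v_i-v_j)$ with $c_{ij}=c_{ji}\ge0$. In particular $M\ge0$ and
$\mu$ is log-concave.
\item[(iii)] With the \emph{stress} $p=\sum_{r\ge1}rw'(x_r-x_0)$ and $\Pi_0=N^{-1/2}\sum_{l=1}^N\tau^lp$ we have
\begin{equation}\label{pert}
\en_N'=\E p,\qquad \en_N''=\sum_{r\ge1}r^2\,\E w''(x_r-x_0)-2\|\Pi_0\|_{-1}^2 .
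\end{equation}
\end{enumerate}
\end{lemma}

Differentiating $\cL f$, and differentiating the eigenvalue equation
$\frac12\operatorname{div}b+\frac12|b|^2=W-E_N$ once and twice, we obtain
\begin{equation}\label{basic}
\nabla\cL=\cA\nabla,\qquad \cL b=-\nabla W,\qquad (\cL M)+M^2=\nabla^2W .
\end{equation}
In the last equation $\cL$ is applied to the entries of $M$.

Let $\be_k=N^{-1/2}(e^{\ii kj})_{j=1}^N$ and define the matrix $D$ by $D\be_k=|e^{\ii k}-1|\be_k$. Thus
$\|Dv\|^2=\sum_j\|v_{j+1}-v_j\|^2$. We compare $\cA$ with the sum of commuting operators $\cD=\cL+D$. Define the
non-negative forms
\[
\cC(v,v')=\sum_{a=1}^N\ip{\partial_av,M\partial_av'},\qquad
\cW(v,v')=\sum_{j=1}^N\sum_{r\ge1}\E\Big[w''(x_{j+r}-x_j)\,\overline{(v_{j+r}-v_j)}\,(v'_{j+r}-v'_j)\Big].
\]

\begin{proposition}[Rigidity]\label{prop:rig}
For all $v,v'\in\cS^N$ we have
\begin{gather}
\ip{\cA v,\cA v'}=\ip{\cL v,\cL v'}+\cC(v,v')+\cW(v,v'),\label{square}\\
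\|Dv\|^2\lesssim\cW(v,v)+\|\cL Dv\|^2,\label{lower}\\
\|\cA v\|\sim\|\cD v\| .\label{two}
\end{gather}
\end{proposition}

We record three consequences. First, if $\cL f=\lambda f$ with $\lambda>0$, then $v=\nabla f$ satisfies
$\cA v=\lambda v$. Since $\sum_jv_j=0$, we have $\|Dv\|\ge4\|v\|/N$. Hence
\begin{equation}\label{gap}
\text{the spectral gap of $\cL$ is }\gtrsim1/N .
\end{equation}

Second, for a function $F$ of the sequence $(g_a)_{a\in\Z}$ that is tempered on $\Sigma$ we put
\[
\wh F_k=N^{-1/2}\sum_{l=1}^Ne^{\ii kl}\tau^lF,\qquad [F]=\sum_{a\in\Z}\|\partial_{g_a}F\| .
\]
The Schwarz inequality gives $|\ip{\nabla\wh F_k,v}|\le[F]\,\|Dv\|$. If $u\in\cS$ is centred and
$v=\frac12\nabla\cL^{-1}u$, then $\ip{\wh F_k,u}=\ip{\nabla\wh F_k,v}$ and
$\|\cA v\|^2=\frac12\|\cL^{1/2}u\|^2$. Therefore
\begin{equation}\label{minus}
\|\wh F_k\|_{-1}\lesssim[F].
\end{equation}

Third, let $y_j=x_j-j\ell$ and define the \emph{phonon coordinates} $u_k=\be_k\cdot y$ for $k\ne0$. They are centred
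functions on $\Sigma$ with $\nabla u_k=\be_k$ and $\tau u_k=e^{-\ii k}u_k$. Let $\gamma_k$ denote $\wh F_k$ for
$F=g_0$. Then $\gamma_0$ is constant and $\gamma_k=(e^{-\ii k}-1)u_k$ for $k\ne0$. By~\eqref{minus},
\begin{equation}\label{ukbound}
\|u_k\|^2\le\|u_k\|_{-1}\|\cL^{1/2}u_k\|\lesssim1/|k| .
\end{equation}
This is the optimal rigidity estimate. The next proposition says that the $u_k$ are approximate eigenfunctions.

\begin{proposition}[Phonons]\label{prop:phonon}
Theorem~\ref{thm:spec}(i) holds. If $N\to\infty$, $\ell\to1/\rho$ and $0\ne k\to0$, then
\[
\|\cL u_k-s|k|u_k\|^2=o(|k|),\qquad s=\sqrt{\en''(1/\rho)} .
\]
\end{proposition}

By~\eqref{vel} we have $v_s=s/\rho$ and $K=\pi\rho^2/s$.

\begin{proof}[Proof of Theorem~\ref{thm:fluct}]
A wave function is determined by its restriction $\Psi$ to $\Omega$. The only constraint is
$\Psi(x_2,\dots,x_N,x_1+L)=\varsigma\Psi(x)$, where $\varsigma=1$ for bosons and $\varsigma=(-1)^{N-1}$ for fermions.
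Separating the centre of mass $\bar x=N^{-1}\sum_{j=1}^Nx_j$, we obtain the eigenbasis
\begin{equation}\label{sep}
\Psi=e^{\ii P\bar x}\psi f,\qquad \cL f=\lambda f,\qquad e^{\ii P\ell}\tau f=\varsigma f,
\end{equation}
with momentum $P$ and energy $E_N+\lambda+P^2/2N$. For bosons, and for fermions with $N$ odd, the ground state has
$f=1$. The same is true for fermions with $N$ large and even, by Theorem~\ref{thm:spec}(ii), whose proof below uses
only~\eqref{sep} and~\eqref{OU}. So the gaps seen from a uniformly chosen particle have law $\mu$, and the
configuration is rotated by an independent uniform angle.

Run the flow~\eqref{flow} in equilibrium for $t\in\R$. Since
$\mathrm du_k(X_t)=-\cL u_k(X_t)\dd t+\be_k\cdot\mathrm dB_t$, Duhamel's formula gives
\begin{equation}\label{OU}
u_k(X_t)=\int_{-\infty}^te^{-s|k|(t-t')}\,\be_k\cdot\mathrm dB_{t'}+R_k(t),\qquad
\|R_k(t)\|\le\frac{\|\cL u_k-s|k|u_k\|}{s|k|}.
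\end{equation}
For $0<k<\pi$ the integrals are independent complex Gaussians of variance $1/(2s|k|)$. The quantity $|k|\|R_k\|^2$
is bounded by~\eqref{ukbound}, and it tends to zero as $N\to\infty$, $k\to0$ by Proposition~\ref{prop:phonon}.
The $R_k$ are mutually orthogonal, because the joint law of the gaps and the noise is invariant under the label
shift. Now use
\[
y_j-y_0=N^{-1/2}\sum_{k\ne0}(e^{-\ii kj}-1)u_k,\qquad
\frac1N\sum_{k\ne0}\frac{|e^{\ii kj}-1|^2}{2s|k|}=\frac{\log j}{\pi s}+O(1).
\]
The remainders contribute $o(\sqrt{\log j})$ in $L^2$, which proves (ii).

For (i) let $k=2\pi m/N$, and let $\bar y$ be the average of the $y_j$. Moments of linear functions under a
log-concave measure are comparable, so~\eqref{ukbound} gives $\E|y_j-\bar y|^4\lesssim(\log N)^2$. By Taylor
expansion,
\[
\sum_{j=1}^Ne^{\ii kx_j/\ell}=e^{\ii k\bar y/\ell}\,\frac{\ii k\sqrt N}{\ell}\,u_k+O_m\Big(\frac{\log N}N\Big)
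\qquad\text{in }L^2 .
\]
The variance of the main term tends to $\pi\rho^2m/s=Km$. The independent phase does not change the limit
law given by~\eqref{OU}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spec}]
Part (i) is contained in Proposition~\ref{prop:phonon}. For (ii) we set
\[
\bL=\frac N{2\pi s}\cL,\qquad a_m=\sqrt{2s|k|}\,u_k,\qquad k=\frac{2\pi m}N .
\]
By~\eqref{OU} and log-concavity, $(a_m)_{m\ge1}$ converges with all moments to a sequence of independent standard
complex Gaussians. Moreover $a_{-m}=\overline{a_m}$ and $\|\bL a_m-|m|a_m\|\to0$.

\emph{Construction of the states.} Let $f$ be a smooth compactly supported function of finitely many of these
variables. The gradients of the $a_m$ are constant, so the chain rule gives
\begin{equation}\label{intertw}
\|\bL[f(a)]-(\mathbf Nf)(a)\|\to0,\qquad
\mathbf N=\sum_{m\ne0}|m|\big(a_m\partial_{a_m}-\partial_{a_m}\partial_{a_{-m}}\big).
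\end{equation}
The normalized Wick monomials $h_{\mathbf n}\propto\;:\!\prod_ma_m^{n_m}\!:$ form an orthonormal basis of the Gaussian
$L^2$ space. They satisfy $\mathbf Nh_{\mathbf n}=|\mathbf n|h_{\mathbf n}$, where $|\mathbf n|=\sum|m|n_m$. We
apply~\eqref{intertw} to smooth cutoffs of $h_{\mathbf n}$ and then remove the cutoff. It follows that the vectors
$h_{\mathbf n}(a)$ are asymptotically orthonormal and that their spectral measures for $\bL$ converge weakly to
$\delta_{|\mathbf n|}$. They are exact eigenvectors of $\tau$, with eigenvalues
$\exp(-2\pi\ii N^{-1}\sum mn_m)$.

\emph{Completeness.} Call a bounded sequence $z_N\in L^2(\mu)$, defined along some subsequence of $N$, \emph{null} if
$\ip{h_{\mathbf n}(a),z_N}\to0$ for all $\mathbf n$. By density in the Gaussian space, one may equivalently test
against all smooth compactly supported functions of finitely many $a_m$, or against all continuous ones of polynomial
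growth. For non-integer $x$, the projection $\one(\bL\le x)$ maps null sequences to null sequences. Let
\[
x_*=\inf\big\{x:\ \|\one(\bL\le x)z_N\|\not\to0\text{ for some null sequence }z_N\big\}.
\]
We have $x_*>0$ by~\eqref{gap}, and we claim that $x_*=\infty$.

Suppose that $x_*<\infty$ and fix $0<\delta<x_*$. There is a centred, normalized null sequence $z$ with spectral
support in $(0,x_*+\delta]$. Let $v=(N/4\pi s)^{1/2}\nabla z$. Then
\begin{equation}\label{vz}
1\lesssim\|v\|^2=\ip{z,\bL z}\le2x_*,\qquad
\Big(\frac N{2\pi s}\Big)^2\|\cA v\|^2=\ip{z,\bL^3z}\le(x_*+\delta)^2\|v\|^2 .
\end{equation}
For fixed $m\ne0$, the Fourier component $\be_k\cdot v$ is again null. Indeed, the adjoint of $\be_k\cdot\nabla$ is
$-\be_{-k}\cdot\nabla+2(\cL u_{-k})$. By Proposition~\ref{prop:phonon}, $\sqrt N$ times this operator maps $f(a)$, with $f$
as in~\eqref{intertw}, to a fixed function of $a$ of linear growth, up to $o(1)$ in $L^2$. The component with $m=0$
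vanishes. By~\eqref{two} and~\eqref{vz}, $N\|Dv\|$ is bounded, so the components with $|m|>m_0$ have total norm
$O(1/m_0)$. The definition of $x_*$ now gives $\|\one(\bL\le x_*-\delta)v\|\to0$.

With $v^{\rm hi}=\one(\bL>2x_*)v$ it follows that
\[
\|\bL v\|^2\ge(x_*-\delta)^2\|v\|^2+\tfrac34\|\bL v^{\rm hi}\|^2-o(1).
\]
Comparing this with~\eqref{square} and~\eqref{vz}, we get
\[
N^2\|\cL v^{\rm hi}\|^2+N^2\cW(v,v)\lesssim\delta x_*\|v\|^2+o(1).
\]
We also have $\|\cL Dv\|\lesssim\|\cL v^{\rm hi}\|+x_*N^{-1}\|Dv\|$. Hence~\eqref{lower} yields
\[
16\|v\|^2\le N^2\|Dv\|^2\lesssim\delta x_*\|v\|^2+o(1).
\]
This is impossible for small $\delta$, so $x_*=\infty$.

\emph{Conclusion.} Let $x>0$ be non-integer. For large $N$, the vectors $\one(\bL\le x)h_{\mathbf n}(a)$ with
$|\mathbf n|<x$ span the range of $\one(\bL\le x)$, since unit vectors in this range orthogonal to all of them would
form a null sequence. The joint eigenvectors of $\bL$ and $\tau$ in this range can therefore be labelled by these
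$\mathbf n$, with eigenvalues $|\mathbf n|+o(1)$ and $\exp(-2\pi\ii N^{-1}\sum mn_m)$. The last condition
in~\eqref{sep} then says that $P$ has the form in~\eqref{haldane} with $(-1)^J=\varsigma$. An energy below
$E_N+\Lambda/L$ forces $|\mathbf n|$ and $J$ to be bounded. Finally $L\lambda\to2\pi v_s|\mathbf n|$ and
$LP^2/2N\to\pi^2\rho J^2/2$, which proves~\eqref{haldane}.
\end{proof}

\section{Rigidity for the ground state flow}\label{sec:rig}

We first bound a single gap in terms of the excitation energy, and then prove Proposition~\ref{prop:rig}.
Assumptions~\ref{B}--\ref{C} and Jensen's inequality give, for $z=x_{j+r}-x_j$ and $n=0,1,2$,
\begin{equation}\label{jensen}
|w^{(n)}(z)|\lesssim z^{-\alpha-n}+z^{-\sigma-n}\lesssim
r^{-\sigma-n}\Big(1+\frac1r\sum_{a=0}^{r-1}g_{j+a}^{-\alpha-n}\Big).
\end{equation}
The function $z|w'(z)|$ obeys the bound with $n=0$. We also have $g^{-\alpha}\lesssim1+w(g)\lesssim1+|w'(g)|$.
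A product of bump functions centred at the points $j\ell$ shows that $E_N\lesssim N$. In particular
$\|b_j\|\lesssim1$, since $\frac12\sum_j\|b_j\|^2$ is the kinetic energy.

\subsection{Force balance}

\begin{lemma}\label{lem:form}
For every $j$ we have $w(g_j)+g_j\lesssim1+\cL$ as quadratic forms, and $\E g_j^{-n}\lesssim_n1$ for all $n>0$.
\end{lemma}

\begin{proof}
For $0\le\epsilon\le1$ let $H_\epsilon=H-\epsilon g_0$, with ground state energy $E(\epsilon)$. For
$\vartheta\in\{0,\frac12\}$ and an index $i$ let
\[
H'=H_\epsilon-\vartheta w(g_i)=-\tfrac12\Delta+W' .
\]
Lemma~\ref{lem:reg}(i)--(ii) holds for $H'$ with the same proof. Write $\E'$ for the expectation in its ground state
and $\mathcal T'$ for the kinetic energy of that state. Since $\frac12W-L\le W'\le W$, we have
$\mathcal T'+\E'W\lesssim N$.

View $W'$ as a function of the $N$ gaps. The force across the $j$-th gap is
\[
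P_j=-\frac{\partial W'}{\partial g_j}=\sum_{a\le j<a'}|w'(x_{a'}-x_a)|-\vartheta\delta_{ij}|w'(g_i)|+\epsilon\delta_{j0}.
\]
We have $\partial_jW'=P_j-P_{j-1}$ and $\E'\partial_jW'=0$. So $\bar P=\E'P_j$ does not depend on $j$. Next,
$x\cdot\nabla g_j=g_j-L\delta_{j0}$ for $0\le j<N$. The virial identity $2\mathcal T'=\E'[x\cdot\nabla W']$
and~\eqref{jensen} therefore give
\[
L\bar P=2\mathcal T'+\E'\sum_jg_jP_j\lesssim\mathcal T'+N+\E'W\lesssim N .
\]

Take $\vartheta=\frac12$. Then $\E'w(g_i)\lesssim1+\E'|w'(g_i)|\le1+2\bar P\lesssim1$. Using the ground state of $H'$
as a trial state for $H_\epsilon$, we get $H'\ge E(\epsilon)-C$. This means that
\begin{equation}\label{wform}
w(g_i)\lesssim1+\big(H_\epsilon-E(\epsilon)\big).
\end{equation}

From now on $\vartheta=0$. We apply~\eqref{wform} to $g_i^{-n}$ times the ground state of $H_\epsilon$ and obtain
$\E'g_i^{-2n-\alpha}\lesssim_n1+\E'g_i^{-2n-2}$. These moments are finite and $\alpha>2$. Hence all negative moments
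of all gaps are bounded, uniformly in $\epsilon$. The case $\epsilon=0$ proves the lemma except for the bound on $g_j$.

For this bound choose $\epsilon=\min\{1,|w'(2\ell)|/4\}$. At least half of the gaps are at most $2\ell$, so
$\bar P\ge|w'(2\ell)|/2$. Hence $Q=P_0-\epsilon\ge0$ satisfies $\E'Q\ge\epsilon$, while $\E'Q^2\lesssim1$
by~\eqref{jensen}. If $g_0>R\ge1$, then every distance $z$ occurring in $Q$ exceeds $R$, so
$|w'(z)|\lesssim R^{-(\sigma-1)/2}z^{-(\sigma+3)/2}$. There are $r$ such distances between $r$-th neighbours, and
$\sum_rr^{1-(\sigma+3)/2}<\infty$. Thus
\[
\epsilon\le\E'Q\lesssim\mathbf P'(g_0\le R)^{1/2}+R^{-(\sigma-1)/2}.
\]
It follows that $\mathbf P'(g_0\le R)\ge c>0$ for some constant $R$. The law of $g_0$ is log-concave on
$(0,\infty)$. Hence $\mathbf P'(g_0>nR)\le(1-c)^n$ and $\E'g_0\lesssim1$. The variational principle gives
$E_N\le E(\epsilon)+C$, and so $\epsilon g_0=H-H_\epsilon\le H-E_N+C$. The label shift gives the same bound for every $j$.
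\end{proof}

\subsection{The square of the linearized generator}

\begin{proof}[Proof of Proposition~\ref{prop:rig}]
We have $\cL(Mv)=(\cL M)v+M\cL v-\sum_a(\partial_aM)\partial_av$. The last identity in~\eqref{basic} then gives
\[
\cA^2v=\cL^2v+\Big[2M\cL v-\sum_a(\partial_aM)\partial_av\Big]+(\nabla^2W)v .
\]
The bracket equals $\sum_a\partial_a^*(M\partial_av)$, where $\partial_a^*=-\partial_a-2b_a$ is the adjoint in
$L^2(\mu)$. This proves~\eqref{square}.

\emph{Lower bound.} Let $Y\in\cS$ and $g=g_j$. Since $\inf_{(0,R]}w''>0$, Lemma~\ref{lem:form} gives
\[
\|Y\|^2\le\E\big[\one(g\le R)|Y|^2\big]+R^{-1}\E\big[g|Y|^2\big]
\le C_R\E\big[w''(g)|Y|^2\big]+CR^{-1}\big(\|Y\|^2+\|\cL Y\|^2\big).
\]
Take $R$ large, put $Y=v_{j+1}-v_j$ and sum over $j$. This proves~\eqref{lower}. Together with~\eqref{square} and
$\|D\|\le2$ it implies $\|\cD v\|\lesssim\|\cA v\|$.

\emph{Upper bound.} For real tempered $\theta$ we have the localization formula
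\begin{equation}\label{ims}
\ip{\theta Y,\cL(\theta Y)}=\operatorname{Re}\ip{\theta^2Y,\cL Y}+\tfrac12\E\big[|\nabla\theta|^2|Y|^2\big].
\end{equation}
We apply Lemma~\ref{lem:form} to $Y/g$ and use~\eqref{ims} with $\theta=1/g$. This yields
\[
\E\big[g^{-\alpha-2}|Y|^2\big]\lesssim\E\big[(1+g^{-4})|Y|^2\big]+\|\cL Y\|^2 .
\]
The term with $g^{-4}$ can be absorbed because $\alpha>2$. By~\eqref{jensen} we conclude that
$\E[w''(x_{j+r}-x_j)|Y|^2]\lesssim r^{-\sigma-2}(\|Y\|^2+\|\cL Y\|^2)$. With $Y=v_{j+r}-v_j$ this gives
\begin{equation}\label{Wupper}
\cW(v,v)\lesssim\sum_{r\ge1}r^{-\sigma-2}\big(r^2\|Dv\|^2+\|\cL v\|^2\big)\lesssim\|\cD v\|^2 .
\end{equation}

The form $\cC$ contains the unknown matrix $M$, and we control it by a bootstrap. Let $\Gamma$ be the best constant in
$\|\cA v\|\le\Gamma\|\cD v\|$ on $\cS^N$. It is finite for each $N$ by Lemma~\ref{lem:reg}(i), since $\cD$ has discrete
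spectrum and its kernel, spanned by $(1,\dots,1)$, is annihilated by $\cA$. The space $\cS^N$ is a core for $\cD$.
Operator monotonicity of the square root, applied to the Friedrichs extension of $\cA$, thus gives
$M\le\cA\le\Gamma\cD$ as forms. For scalar $Y$ we have
$\sum_a\ip{\partial_aY,\cL\partial_aY}\le\ip{\nabla Y,\cA\nabla Y}=2\|\cL Y\|^2$. Therefore
\[
\cC(v,v)\le\Gamma\sum_a\ip{\partial_av,\cD\partial_av}\le2\Gamma\ip{v,\cL\cD v}\le2\Gamma\|\cD v\|^2 .
\]
Now~\eqref{square} and~\eqref{Wupper} imply $\Gamma^2\le C+2\Gamma$, so $\Gamma\lesssim1$.
\end{proof}

We will need one more bound on $\cC$. By~\eqref{square} we have
$\|\cL\nabla Y\|^2\le\|\cA\nabla Y\|^2=2\|\cL^{3/2}Y\|^2$ for scalar $Y$, and by~\eqref{two} we have
$\|Mv\|\lesssim\|\cD v\|$. Hence
$\sum_a\|M\partial_av\|^2\lesssim\sum_a\|\cD\partial_av\|^2\lesssim\|\cL^{1/2}\cD v\|^2$, and so
\begin{equation}\label{Cbound}
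|\cC(v',v)|\lesssim\|\cL^{1/2}v'\|\,\|\cL^{1/2}\cD v\| .
\end{equation}

\section{Maximum principle and localization}\label{sec:loc}

\subsection{The heat equation on the labels}

Drive the flow~\eqref{flow} from all initial points by the same Brownian motion. By Lemma~\ref{lem:reg}(ii), a
derivative $\xi(t)$ of $X_t$ with respect to the initial point solves
\begin{equation}\label{heat}
\partial_t\xi_i=\sum_{j\ne i}c_{ij}(X_t)(\xi_j-\xi_i).
\end{equation}
For a label $l$ we write $|l|$ for its distance to $N\Z$.

\begin{lemma}\label{lem:max}
Let $G$ be a smooth function on $\Sigma$ with $|\partial_lG|\le1$ for all $l$.
\begin{enumerate}
\item[(i)] \emph{(Maximum principle.)} We have $|\partial_je^{-t\cL}G|\le1$ pointwise, for all $j$ and $t\ge0$.
\item[(ii)] \emph{(Finite speed of propagation.)} If $\partial_lG=0$ for $|l-j|\le R$, where $R\ge1$, then
$\|\partial_je^{-t\cL}G\|^2\lesssim t/R$.
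\end{enumerate}
\end{lemma}

\begin{proof}
The flow is the Doob transform by the ground state, so it never leaves $\Omega$. It contracts Euclidean distances,
since $M\ge0$ and $\Omega$ is convex. We may therefore differentiate under the expectation:
\[
\partial_je^{-t\cL}G(x)=\E_x\sum_lU_{lj}(0,t)\,\partial_lG(X_t),
\]
where $U(t',t)$ is the propagator of~\eqref{heat}. The rates $c_{ij}$ are symmetric and non-negative, so $U$ is doubly
stochastic. This proves (i). It also reduces (ii) to the bound $\sum_{|l|>R}\E U_{l0}(0,t)\lesssim t/R$ for the flow
in equilibrium.

We have $U(0,t)\be_q-\be_q=-\int_0^tU(t',t)M(X_{t'})\be_q\dd t'$. The matrices $U$ are $\ell^2$ contractions, and
$\|M\be_q\|=\|\cA\be_q\|\lesssim|q|$ by~\eqref{two}. Pairing with $\be_q$ and using shift invariance, we get
\[
\sum_l(1-\cos ql)\,\E U_{l0}(0,t)\lesssim t|q| .
\]
Average over $q=2\pi m/N$ with $0\le m<\lceil N/R\rceil$. For $|l|>R$ the average of $\cos ql$ is at most $\frac12$,
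and the bound follows.
\end{proof}

\subsection{Quasi-local functions}

A \emph{test function} is a real $C_c^\infty((0,\infty)^I)$ function of the gaps $(g_a)_{a\in I}$, where
$I\subset\Z$ is finite and independent of $N$. Constants are included. A \emph{weight} is a bounded, piecewise
continuous real function of time with compact support.

\begin{definition}
A \emph{basic function} is a product $A_1A_2$, where $A_i=\int_0^\infty\kappa_i(t)e^{-t\cL}F_i\dd t$ with weights
$\kappa_i$ and test functions $F_i$. A family $Z=Z_{N,\ell}\in L^2(\mu)$ is \emph{quasi-local} if, for each
$\delta>0$, it lies within $L^2$ distance $\delta$ of a finite linear combination of basic functions, for all large
$N$ and all $\ell$. The coefficients, weights and test functions must not depend on $N$ or $\ell$.
\end{definition}

We call functions $f_N(\ell)$ \emph{asymptotically equicontinuous} if
$\limsup_N\sup_{|\ell-\ell'|\le\delta}|f_N(\ell)-f_N(\ell')|\to0$ as $\delta\to0$. The next lemma is proved in
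Appendix~\ref{app:BL}.

\begin{lemma}\label{lem:ql}
If $Z$ is quasi-local, then $\E Z$ is asymptotically equicontinuous, and
\[
\lim_{\eta\to0}\limsup_{N\to\infty}\;\sup_\ell\;\sup\big\{|\Cov(Z,Y)|:\ \|Y\|\le1,\ \|\tau Y-Y\|\le\eta\big\}=0 .
\]
\end{lemma}

\subsection{Localization of the corrector}

For $T>0$ let $\kappa_T(t)=\min\{t,2T-t\}_+$ and
\begin{equation}\label{QT}
Q_T(\lambda)=\Big(\frac{1-e^{-T\lambda}}\lambda\Big)^2=\int_0^\infty\kappa_T(t)e^{-t\lambda}\dd t,\qquad
\lambda Q_T(\lambda)=\int_0^\infty\kappa_T'(t)e^{-t\lambda}\dd t .
\end{equation}
For a test function $F$ we define the \emph{corrector} and its \emph{flux} by
\begin{equation}\label{corr}
\varphi=\nabla Q_T(\cL)\wh F_k,\qquad \fj_k=\sum_a\partial_{g_a}F-\sqrt N\,\nabla p\cdot\varphi .
\end{equation}
Here $\nabla p\cdot\varphi=\sum_rrw''(x_r-x_0)(\varphi_r-\varphi_0)$. The maximum principle gives the pointwise bound
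\begin{equation}\label{phibound}
\sqrt N\max_j|\varphi_j|\lesssim_FT^2 .
\end{equation}

By~\eqref{jensen} and Lemma~\ref{lem:form} we have $\|w''(x_r-x_0)\|\lesssim r^{-\sigma-2}$, and the same holds in every
$L^n$. Hence $[p]\lesssim1$. Moreover,
\begin{equation}\label{approx}
\text{for every $\delta>0$ there is a test function $\beta$ with $[p-\beta]\le\delta$ for all $N$ and $\ell$.}
\end{equation}
To see this, keep the terms $r\le R$ in $p$ and multiply by $\prod_{0\le a<R}\chi(g_a)$. Here
$\chi\in C_c^\infty(0,\infty)$ equals one on a large compact interval and satisfies $|\chi'(g)|\lesssim1/g$. The
probability that a gap lies outside this interval is uniformly small, because $\E(g+g^{-1})\lesssim1$.

By shift invariance, the mean of $\fj_0$ equals
\begin{equation}\label{ST}
S_T(F)=\sum_a\E\,\partial_{g_a}F-2\ip{\Pi_0,\cL Q_T(\cL)\wh F_0}.
\end{equation}
This expression is linear in $F$ and also makes sense for $F=p$. Since $\lambda Q_T(\lambda)\le1/\lambda$, the
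bound~\eqref{minus} gives $|S_T(F)|\lesssim[F]$, uniformly in $T$.

\begin{lemma}\label{lem:flux}
Fix $T$ and a test function $F$. Then $\|\fj_k-\fj_0\|\to0$ as $N\to\infty$ and $k\to0$. For every $\delta>0$ there
are a quasi-local $Z$ and a uniformly bounded $Z'\in\cS$ such that
\[
\|\fj_0-Z-\cL Z'\|\le\delta\qquad\text{for all large $N$.}
\]
In particular, $S_T(F)$ is asymptotically equicontinuous.
\end{lemma}

\begin{proof}
By~\eqref{phibound} and~\eqref{approx}, we may replace $p$ in~\eqref{corr} by a test function $\beta$, with an
arbitrarily small $L^2$ error. Then only finitely many components of $\varphi$ occur. By Lemma~\ref{lem:max}(ii) we may
also restrict the sum defining $\wh F_k$ to $|l|\le R$, with an error $O_{\beta,F,T}(R^{-1/2})$ that is uniform in $k$.
What remains of $\fj_k$ is
\[
\sum_a\partial_{g_a}F-\sum_{|l|\le R}e^{\ii kl}\,\nabla\beta\cdot\nabla G_l,\qquad G_l=Q_T(\cL)\tau^lF .
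\]
The summands are bounded, which proves the first claim.

Next we use the identity
\[
\nabla\beta\cdot\nabla G_l=\beta\,\cL G_l+G_l\,\cL\beta-\cL(\beta G_l).
\]
The last term contributes to $\cL Z'$. By~\eqref{QT}, both $G_l$ and $\cL G_l$ are bounded and have the form of a
factor $A_i$. It remains to approximate $\beta$ and $\cL\beta$ by such factors.

Every test function $\beta$ satisfies $\|\cL\beta\|\lesssim_\beta1$, because $\|b_j\|\lesssim1$. Applying this to the
finitely many non-zero $\partial_j\beta$, we get
$\|\cL^{3/2}\beta\|\sim\|\cA\nabla\beta\|\lesssim\|\cD\nabla\beta\|\lesssim_\beta1$. Since
$0\le1-t^{-2}Q_t(\lambda)\le(t\lambda)^{1/2}$, it follows that
\[
\|\beta-t^{-2}Q_t(\cL)\beta\|+\|\cL\beta-t^{-2}\cL Q_t(\cL)\beta\|\lesssim_\beta t^{1/2}.
\]
Hence $\beta\,\cL G_l$, $G_l\,\cL\beta$ and all test functions are quasi-local. This proves the second claim. The last one
follows from Lemma~\ref{lem:ql} and $\E\cL Z'=0$.
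\end{proof}

\section{Proof of Proposition~\ref{prop:phonon}: homogenization of the stress}\label{sec:hom}

By~\eqref{basic} we have $\cL^2u_k=\be_k\cdot\nabla W$. This is Newton's equation for the phonon coordinate, and it reads
\begin{equation}\label{newton}
\cL^2u_k=(e^{\ii k}-1)\Pi_k,\qquad \Pi_k=\wh{(p^{(k)})}_k,\qquad
p^{(k)}=\sum_{r\ge1}\Big(\sum_{a=0}^{r-1}e^{\ii ka}\Big)w'(x_r-x_0).
\end{equation}
Note that $p^{(0)}=p$. By dominated convergence, $[p^{(k)}-p]\to0$ as $k\to0$, uniformly in $N$. The following
replacement closes the equation.

\begin{proposition}\label{prop:BG}
Along any sequence with $N\to\infty$, $k\to0$ and $\epsilon\to0$, where $k=0$ is allowed, we have
\[
\big\|\one(0<\cL\le\epsilon)\,(\Pi_k-\en_N''\gamma_k)\big\|_{-1}\to0 .
\]
Moreover, $\en_N''$ is bounded and asymptotically equicontinuous.
\end{proposition}

\subsection{Plan of the proof}

Let $u=u_N$ have spectral support in $(0,\epsilon]$ and satisfy $\|\cL^{1/2}u\|=1$. Put $v=\frac12\nabla\cL^{-1}u$.
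Then $\ip{G,u}=\ip{\nabla G,v}$ for all $G\in\cS$, and $\|\cD v\|\lesssim1$. After passing to a subsequence, the spectral
measures of the vectors $\cD v$ for the operator $\cD$ converge vaguely on $[0,\infty)$ to a finite measure
$\mathfrak m$. We will show that along this subsequence, for every test function $F$,
\begin{equation}\label{goal}
\lim_{T\to\infty}\limsup_{N\to\infty}\big|\ip{\wh F_k,u}-S_T(F)\ip{\gamma_k,u}\big|=0 .
\end{equation}
The argument has three phases.
\begin{itemize}
\item[\textbf{Phase 1.}] We subtract the corrector. After this only the part of $v$ that is slow both in time and in
the label contributes.
\item[\textbf{Phase 2.}] The slow part is paired with the flux. By Section~\ref{sec:loc} the flux may be replaced by its
mean, which gives~\eqref{goal}.
\item[\textbf{Phase 3.}] We use~\eqref{goal} at $k=0$ to identify this mean with $\en_N''$.
\end{itemize}
In the first two phases, constants may depend on $F$.

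\subsection{Phase 1: Reduction to the slow part}

Let $f_T(\lambda)=1-(1-e^{-T\lambda})^2$, so that $0\le f_T(\lambda)\le\min\{1,2e^{-T\lambda}\}$, and set
\[
\zeta=\nabla f_T(\cL)\wh F_k=\nabla\wh F_k-\cA^2\varphi .
\]
By~\eqref{minus} and the support condition on $u$ we have $\ip{\wh F_k,u}=\ip{\zeta,v}+O(T^2\epsilon^2)$.

We have two bounds on $\zeta$. First, $\|\zeta\|\lesssim T^{-1}\|\wh F_k\|_{-1}$. Second,
$\zeta=\cA\nabla\cL^{-1}f_T(\cL)(\wh F_k-\E\wh F_k)$, and the field to which $\cA$ is applied has norm
$\lesssim\|\wh F_k\|_{-1}$. Together with~\eqref{two} and~\eqref{minus}, these give
\[
|\ip{\zeta,v'}|\lesssim\min\big\{T^{-1}\|v'\|,\ \|\cD v'\|\big\},\qquad v'\in\cS^N .
\]
Fix $0<\eta<T^{-1/2}\le1$ and let $v^\eta=\one(\cD\le\eta)v$. We use the first bound for the part of $v$ with
$\cD>T^{-1/2}$, and the second for the part with $\eta<\cD\le T^{-1/2}$. This yields
\begin{equation}\label{phase1}
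\limsup_{N\to\infty}\big|\ip{\wh F_k,u}-\ip{\zeta,v^\eta}\big|\lesssim T^{-1/2}+\mathfrak m\big((0,T^{-1/2}]\big)^{1/2}.
\end{equation}
The right hand side does not depend on $\eta$ and tends to zero as $T\to\infty$.

\subsection{Phase 2: Averaging of the flux}

By~\eqref{square},
\[
\ip{\zeta,v^\eta}=\ip{\nabla\wh F_k,v^\eta}-\cW(\varphi,v^\eta)-\ip{\varphi,\cL^2v^\eta}-\cC(\varphi,v^\eta).
\]
We have $\|\varphi\|\lesssim_T1$ by~\eqref{phibound}. By~\eqref{minus} we also have
$\ip{\varphi,\cL\varphi}\le\ip{\varphi,\cA\varphi}=2\|\cL Q_T(\cL)\wh F_k\|^2\lesssim_T1$. Hence the third term is
$O_T(\eta)$, and the fourth is $O_T(\eta^{1/2})$ by~\eqref{Cbound}.

For the first two terms we set
\[
Y_a=N^{-1/2}\sum_{l=1}^Ne^{-\ii kl}\tau^{-l}\big(v^\eta_{l+a+1}-v^\eta_{l+a}\big),\qquad Y=Y_0 .
\]
Then $Y_a=e^{\ii ka}\tau^aY$, and the Schwarz inequality gives
\begin{equation}\label{slow}
\|Y\|\le\|Dv^\eta\|\lesssim1,\qquad \|Y_{a+1}-Y_a\|\le\|D^2v^\eta\|\lesssim\eta,\qquad
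\|\cL Y\|\le\|\cL Dv^\eta\|\lesssim\eta .
\end{equation}
In particular $\|\tau Y-Y\|\lesssim\eta+|k|$. The corrector is covariant, $\varphi_{j+l}=e^{\ii kl}\tau^l\varphi_j$. So
shift invariance gives
\begin{align*}
\ip{\nabla\wh F_k,v^\eta}-\cW(\varphi,v^\eta)
&=\sum_a\ip{\partial_{g_a}F,Y_a}-\sqrt N\sum_{r\ge1}\sum_{a=0}^{r-1}\ip{w''(x_r-x_0)(\varphi_r-\varphi_0),Y_a}\\
&=\ip{\fj_k,Y}+O_T(\eta).
\end{align*}
In the last step we used~\eqref{phibound},~\eqref{slow} and $\sum_rr^2\|w''(x_r-x_0)\|\lesssim1$.

By Lemma~\ref{lem:flux} we may replace $\fj_k$ by $\fj_0$, and write $\fj_0=Z+\cL Z'$ up to an error $\delta$ in $L^2$.
The covariance of $\cL Z'$ with $Y$ is $\ip{Z',\cL Y}=O_{\delta,T}(\eta)$. The covariance of $Z$ with $Y$ is controlled by
Lemma~\ref{lem:ql}. Letting $N\to\infty$, then $\eta\to0$ and finally $\delta\to0$, we find
\[
\lim_{\eta\to0}\limsup_{N\to\infty}\big|\ip{\zeta,v^\eta}-S_T(F)\,\E Y\big|=0 .
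\]
The constant field $\nabla\gamma_k$ is a multiple of $\be_k$, on which $\cD$ has eigenvalue $|e^{\ii k}-1|$. This is at most
$\eta$ for large $N$. Therefore $\E Y=\ip{\nabla\gamma_k,v^\eta}=\ip{\nabla\gamma_k,v}=\ip{\gamma_k,u}$. Together
with~\eqref{phase1} this proves~\eqref{goal}.

\subsection{Phase 3: Identification of the coefficient}

\begin{proof}[Proof of Proposition~\ref{prop:BG}]
We have $|\ip{\gamma_k,u}|\lesssim1$. Both $\ip{\wh F_k,u}$ and $S_T(F)$ are bounded by $C[F]$, uniformly in $T$ and $N$.
By~\eqref{approx} and $[p^{(k)}-p]\to0$, the limit~\eqref{goal} therefore implies
\begin{equation}\label{goalp}
\lim_{T\to\infty}\limsup_{N\to\infty}\big|\ip{\Pi_k,u}-S_T(p)\ip{\gamma_k,u}\big|=0 .
\end{equation}
This holds along a subsequence of any given sequence of data $(N,\ell,k,\epsilon,u)$.

For $k=0$ we have $\ip{\gamma_0,u}=0$. Since the data were arbitrary, we conclude that
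\[
\lim_{\epsilon\to0}\limsup_{N\to\infty}\sup_\ell\|\one(0<\cL\le\epsilon)\Pi_0\|_{-1}=0 .
\]
On the other hand,~\eqref{pert} and~\eqref{ST} give
\[
0\le S_T(p)-\en_N''=2\|f_T(\cL)^{1/2}\Pi_0\|_{-1}^2\le2\|\one(0<\cL\le\epsilon)\Pi_0\|_{-1}^2+Ce^{-T\epsilon}.
\]
Hence $\limsup_N\sup_\ell|S_T(p)-\en_N''|\to0$ as $T\to\infty$. Inserting this into~\eqref{goalp} proves the first claim
by duality. Finally, $S_T(p)$ is bounded, and it is asymptotically equicontinuous by Lemma~\ref{lem:flux}
and~\eqref{approx}. So the same holds for $\en_N''$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:phonon}]
The convergence $\en_N\to\en$ is shown in Appendix~\ref{app:TL}. By Proposition~\ref{prop:BG} and the Arzel\`a--Ascoli
argument, every subsequence of $\en_N''$ has a further subsequence that converges locally uniformly to a continuous
function. This function must be the distributional second derivative of $\en$. Thus $\en\in C^2$ and $\en_N''\to\en''$
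locally uniformly.

Let $0\ne k\to0$, $\epsilon=|k|^{1/2}$ and $\varkappa=|e^{\ii k}-1|$. Define a probability measure $\nu$ on $(0,\infty)$ by
$\int f\dd\nu=2\ip{u_k,\cL f(\cL)u_k}$. By~\eqref{two},
\begin{equation}\label{third}
\int\lambda^2\dd\nu=\|\cA\be_k\|^2\lesssim k^2 .
\end{equation}
Equation~\eqref{newton} gives $(\cL^2-\en_N''\varkappa^2)u_k=(e^{\ii k}-1)(\Pi_k-\en_N''\gamma_k)$. So
Proposition~\ref{prop:BG} states that
\begin{equation}\label{conc}
\int_{(0,\epsilon]}\frac{(\lambda^2-\en_N''\varkappa^2)^2}{\lambda^2}\dd\nu=o(k^2).
\end{equation}

First take $k=2\pi/N$. By~\eqref{gap}, $\nu$ is supported in $[c\varkappa,\infty)$ for some constant $c>0$.
By~\eqref{third}, $\nu((0,\epsilon])\to1$. If $\en_N''\le c^2/2$ along a subsequence, then the integrand in~\eqref{conc} is
at least $c^2\varkappa^2/4$, a contradiction. Thus $\en''>0$.

For general $k$ put $\omega=\varkappa\sqrt{\en_N''}=(1+o(1))s|k|$. For $\lambda\le\epsilon$ we use
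$(\lambda+\omega)^2\ge4\lambda\omega$, and for $\lambda>\epsilon\ge\omega$ we use $(\lambda-\omega)^2\le\lambda^2$. We obtain
\[
2\|\cL u_k-\omega u_k\|^2=\int\frac{(\lambda-\omega)^2}\lambda\dd\nu
\le\frac1{4\omega}\int_{(0,\epsilon]}\frac{(\lambda^2-\omega^2)^2}{\lambda^2}\dd\nu+\frac1\epsilon\int\lambda^2\dd\nu=o(|k|).
\]
By~\eqref{ukbound} we may replace $\omega$ by $s|k|$.
\end{proof}

\appendix

\section{Regularity and monotonicity of the ground state}\label{app:reg}

\begin{proof}[Proof of Lemma~\ref{lem:reg}]
In this proof $N$ is fixed, constants may depend on it, and $\|\cdot\|_2$ refers to Lebesgue measure. Let
$d=\min_jg_j$. Then $W\sim d^{-\alpha}$, and derivatives of $W$ of order $n$ are $O(d^{-\alpha-n})$.

(i) For $\phi\in\operatorname{Dom}(H)$ and a real Lipschitz function $\theta$, the localization formula gives
\[
\int W\theta^2|\phi|^2\le\operatorname{Re}\int\theta^2\bar\phi\,H\phi+\frac12\int|\nabla\theta|^2|\phi|^2 .
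\]
Take $\theta=\min\{d^{-a},R\}$ with $a\ge\alpha/2$, so that $|\nabla\theta|\lesssim_a\theta/d$. Since $\alpha>2$, the last
term can be absorbed near the boundary. Letting $R\to\infty$ we get
\[
\|d^{-a-\alpha/2}\phi\|_2\lesssim_a\|d^{-a+\alpha/2}H\phi\|_2+\|\phi\|_2 .
\]
By iteration, every $\phi\in\bigcap_n\operatorname{Dom}(H^n)$ has $d^{-a}\phi\in L^2$ for all $a$.

On a ball of radius $cd(x)^{\alpha/2}$ around $x$, rescaled to unit size, the potential and its derivatives are bounded.
Interior elliptic estimates on these balls show that $\psi\cS=\bigcap_n\operatorname{Dom}(H^n)$ consists exactly of the
smooth functions that vanish at $\partial\Sigma$ to infinite order together with all their derivatives. Harnack's
inequality on the same balls shows that derivatives of $\log\psi$ of order $n\ge1$ are $O(d^{-n\alpha/2})$. This gives the
statements about $b$ and $\cS$. It also gives $|M|\lesssim d^{-\alpha}$, so the bound on $\|Mv\|$ is the case
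$a=\alpha/2$ above.

(ii) Call $f\ge0$ \emph{log-supermodular} if $f(x\vee x')f(x\wedge x')\ge f(x)f(x')$ for the coordinatewise order.
Products, marginals and pointwise limits of such functions are log-supermodular~\cite{KR}. A log-concave function of the
difference of two coordinates is log-supermodular. Hence so are $e^{-tW}\one_\Omega$ and the Gaussian kernel
$\exp(-|x-x'|^2/2t)$.

The function $e^{-TH}1$ is a pointwise limit of time discretizations of its Feynman--Kac formula, which are built from these
two factors. Moreover $e^{TE_N}e^{-TH}1$ converges pointwise to a positive multiple of $\psi$. So $\psi$ is log-supermodular,
which means that $c_{ij}=\partial_i\partial_j\log\psi\ge0$ for $i\ne j$. Translation invariance gives $\sum_jM_{ij}=0$.

(iii) After the substitution $x\to\ell x$, the operators $H$ form a smooth family on a fixed simplex with a common domain.
Hence $E_N$ and $\psi$ are smooth in $\ell$. Differentiating the eigenvalue equation shows inductively that the
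$\ell$-derivatives of $\psi$ lie in $\psi\cS$.

We may therefore also differentiate the equation at fixed $y_j=x_j-j\ell$, where the Laplacian does not depend on $\ell$, and
integrate by parts without boundary terms. This gives the usual formulas $E_N'=\E\partial_\ell W$ and
$E_N''=\E\partial_\ell^2W-2\|\partial_\ell W\|_{-1}^2$. Since $\partial_\ell W=\sqrt N\,\Pi_0$, they are~\eqref{pert}.
\end{proof}

\section{Concentration in path space}\label{app:BL}

We use two results from~\cite{BL}. Marginals of log-concave functions are log-concave (Pr\'ekopa's theorem). If a probability
density on an open convex set is proportional to $e^{-V}$ with $\nabla^2V>0$, then
$\Var f\le\E[\nabla f\cdot(\nabla^2V)^{-1}\nabla f]$ (the Brascamp--Lieb inequality). We apply both to time discretizations
of Feynman--Kac weights, with all time integrals replaced by Riemann sums. These weights are bounded and converge for almost
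every Brownian path. So the resulting bounds pass to the continuum limit.

\begin{proof}[Proof of Lemma~\ref{lem:ql}]
It suffices to treat a basic function $Z=A_1A_2$, and constants may depend on it. Run the flow in equilibrium. By
reversibility and the Markov property, $Z$ is the conditional expectation, given the gaps at time zero, of
\[
\Phi=\int\kappa_1(t)F_1(X_{-t})\dd t\int\kappa_2(t)F_2(X_t)\dd t .
\]
Let the weights be supported in $[0,t_0]$. For a variation $h_j(t)$ of the gaps put
\[
\mathfrak q(h)=\sum_{j=1}^N\int w''(g_j(t))\,h_j(t)^2\dd t .
\]
By convexity, the second variation of $\int W(X_t)\dd t$ is at least $\mathfrak q$. The derivatives of the $F_i$ are supported
where the gaps involved lie in a compact set, and there $w''\gtrsim1$. So the first and second variations of $\Phi$ satisfy
\begin{equation}\label{variation}
|\delta\Phi|^2+|\delta^2\Phi|\lesssim\sum_{j\in I}\int_{-t_0}^{t_0}w''(g_j(t))\,h_j(t)^2\dd t
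\end{equation}
for a fixed finite set $I$.

\emph{The covariance bound.} On $[-t_0,t_0]$ the path has density proportional to
$\psi(X_{-t_0})\psi(X_{t_0})\exp(-\int W)$ with respect to Wiener measure with Lebesgue initial distribution, and $\psi$ is
log-concave. For $R\le N$ let $\Phi_R=R^{-1}\sum_{l=1}^R\tau^l\Phi$. Then~\eqref{variation} gives
$|\delta\Phi_R|^2\lesssim\mathfrak q/R$, so $\Var\Phi_R\lesssim1/R$ by the Brascamp--Lieb inequality. If $\|Y\|\le1$ and
$\|\tau Y-Y\|\le\eta$, then
\[
|\Cov(Z,Y)|\le|\Cov(\Phi_R,Y(X_0))|+CR\eta\lesssim R^{-1/2}+R\eta .
\]
Choosing $R\sim\eta^{-2/3}$ proves the second claim.

\emph{Equicontinuity.} For $T\gg t_0$, let $\Xi$ be the sum over all $N$ label shifts of $\Phi$, integrated over time shifts in
$[t_0,T-t_0]$. By~\eqref{variation} we have $|\delta\Xi|^2\lesssim NT\mathfrak q$ and $|\delta^2\Xi|\lesssim\mathfrak q$. Define
\[
f(\ell,\epsilon)=-\frac1{NT}\log\int_\Sigma\mathrm dx\;
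\E_x^{\rm Wiener}\exp\Big(-\int_0^TW\dd t+\epsilon\,\Xi\Big),
\]
where $W=+\infty$ outside $\Sigma$. In the variables $y_j=x_j-j\ell$, the gaps are linear functions of $(y,\ell)$ and Wiener
measure does not depend on $\ell$. For $|\epsilon|\le\epsilon_0$, with a small constant $\epsilon_0$, the negative of the
exponent has second variation at least $\mathfrak q/2$. So $f$ is convex in $\ell$ by Pr\'ekopa's theorem, and
$|\partial_\epsilon^2f|\lesssim1$ by the Brascamp--Lieb inequality.

Let $T\to\infty$ at fixed $N$. Then $f(\ell,0)\to\en_N(\ell)$ and $-\partial_\epsilon f(\ell,0)\to\E\Phi=\E Z$, because $H$ has a
spectral gap. Also $|f(\ell,\epsilon)-f(\ell,0)|\lesssim1$. For large $T$, the function $f$ is thus bounded on a slightly larger
interval of $\ell$, and hence Lipschitz in $\ell$ by convexity, with constants independent of $N$. Comparing
$\partial_\epsilon f$ with a difference quotient we obtain
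\[
|\partial_\epsilon f(\ell,0)-\partial_\epsilon f(\ell',0)|\lesssim\epsilon+|\ell-\ell'|/\epsilon,\qquad0<\epsilon\le\epsilon_0 .
\]
So $\E Z$ is $\frac12$-H\"older continuous in $\ell$, uniformly in $N$.
\end{proof}

\section{The thermodynamic limit}\label{app:TL}

By~\eqref{pert},~\eqref{jensen} and Lemma~\ref{lem:form}, the functions $\en_N$ are locally uniformly Lipschitz. Fix
$\delta>0$ and a normalized real $\chi\in C_c^\infty(0,1)$. The function $\chi(x_1)\psi(x)$ on $\Omega$ describes $N$ particles
in $(0,N\ell+1)$. Since $w\ge0$, its energy without periodic images is at most $E_N+\frac12\int(\chi')^2$.

For $N'\gg N$, place $\lfloor N'/N\rfloor$ copies of this state with period $N(\ell+\delta)$ on a circle of length
$N'(\ell+2\delta)$. Put the fewer than $N$ remaining particles into the free space, at a cost that is bounded independently of
$N'$. Each copy interacts with the other copies and with all periodic images with energy $O_\delta(N^{2-\sigma})$. Therefore
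\[
\limsup_{N'\to\infty}\en_{N'}(\ell+2\delta)\le\en_N(\ell)+O_\delta(N^{-1}+N^{1-\sigma}).
\]
Take the lower limit in $N$ and then let $\delta\to0$, using the Lipschitz bound. This shows that $\lim_N\en_N(\ell)$ exists.

\end{document}
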